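\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Serre's problem for conic bundles of rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre's upper bound for the number of soluble fibres of a conic bundle over the projective line is shown to be sharp, over every number field, when the non-split fibres have total degree at most four.
\end{abstract}

\maketitle

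\section{Introduction}

By the Hasse--Minkowski theorem it is easy to decide whether a given conic over a number field $k$ has a rational point. It is much harder to say how often this happens in a family. Let $\pi : Y \to \PP^1_k$ be a conic bundle, i.e.\ a smooth projective surface fibred into plane conics, and let
$$\mathcal{N}(\pi, T) := |\{ t \in \PP^1(k) : \mathcal{H}(t) \leq T, \ Y_t(k) \neq \emptyset\}|, \qquad \mathcal{H}(x:y) = \prod_v \max(|x|_v, |y|_v).$$
There are $\asymp T^2$ points of height at most $T$. A fibre is called split if it contains a geometrically integral open subscheme. In a conic bundle, the non-split fibres are the pairs of conjugate lines. Suppose that they lie over the closed points $m_1, \ldots, m_r$, and call $d = \sum_i \deg m_i$ the \emph{rank} of $\pi$. In 1990 Serre \cite{Se} proved
\begin{equation}\label{serre}
\mathcal{N}(\pi, T) \ll T^2 (\log T)^{-r/2}
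\end{equation}
(see \cite[Theorem 1.2]{LS} for general $k$) and asked whether this is the true order of magnitude.

To see the difficulty, take $k = \Q$ and the conics $u^2 + v^2 = F(x, y)$, where $F$ is a binary form of even degree $d$. The values of $F$ have size $T^d$, and lattice point counting controls their divisibility by moduli up to about $T^2$. A lower bound from the half-dimensional sieve requires moduli beyond $T^{d/2}$. Rank four is therefore \emph{exactly the point at which this sieve stops working}. Our main result settles this case.

\begin{theorem}\label{thm1}
Let $k$ be a number field and $\pi : Y \to \PP^1_k$ a conic bundle of rank at most $4$ with $r$ non-split fibres. If some smooth fibre has a $k$-point, then
$$\mathcal{N}(\pi, T) \asymp \frac{T^2}{(\log T)^{r/2}}$$
as $T \to \infty$.
\end{theorem}

This covers all Ch\^atelet surfaces and all conic bundles on quartic del Pezzo surfaces. For instance, let $F \in \mathbb{Z}[x, y]$ be a separable quartic form, some non-zero value of which is a sum of two squares, and let $r$ be the number of its irreducible factors that remain irreducible over $\Q(i)$. Then
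\begin{equation}\label{quartic}
|\{ |x|, |y| \leq T : (x, y) = 1, \ F(x, y) \text{ is a sum of two squares}\}| \asymp T^2 (\log T)^{-r/2}.
\end{equation}

For $k = \Q$, Serre's problem was solved by Sofos \cite{So} in rank at most $3$, and by Loughran and Matthiesen \cite{LM} when all the $m_i$ are rational. Leung and Pandey \cite{LP} recently obtained a power saving in the divisor problem for $x^4 + y^4$. They expect this to lead to an analogue of \eqref{quartic} for that form, a question they attribute to Loughran, and they leave general quartic forms to future work. I know of no earlier proof of \eqref{quartic} for a form that is irreducible over $\Q(i)$.

The argument uses nothing about the fibres except their splitting fields, and it also gives a new case of the fibration method.

\begin{theorem}\label{thm2}
Let $Y$ be a smooth projective irreducible variety over $k$, and let $\pi : Y \to \PP^1_k$ have geometrically integral generic fibre. Suppose that $\pi$ has rank $2$, $3$ or $4$, and that each of its $r$ non-split fibres becomes split over a quadratic extension of its field of definition.

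{\rm (a)} If some smooth fibre over $\PP^1(k)$ is everywhere locally soluble, then $Y_t$ is everywhere locally soluble for $\gg T^2 (\log T)^{-r/2}$ points $t \in \PP^1(k)$ of height at most $T$.

{\rm (b)} Suppose that the geometric generic fibre is rationally connected. If $Y_t(k)$ is dense in the Brauer--Manin set of $Y_t$ for all but finitely many $t \in \PP^1(k)$, then $Y(k)$ is dense in the Brauer--Manin set of $Y$.
\end{theorem}

In rank at most $3$, part (b) is a theorem of Harpaz, Wei and Wittenberg \cite{HWW}, and we use their reduction to a strong approximation problem. For conic bundles (b) was known before, see \cite{CSS, CT}. Over $\Q$ there are also results in arbitrary rank when all, or all but one, of the $m_i$ are rational \cite{HW, AW}.

Here is an outline of the proof in rank $4$. Let $K = k[\theta]$ be the product of the residue fields of the $m_i$, and $L$ the product of their quadratic splitting fields. We count solutions of $N_{L/K}(\xi) = x - \theta y$ with a power saving (Theorem \ref{thm3}), and then sieve $\xi$ so that each point $(x : y)$ occurs boundedly often. The equation amounts to two quadratic equations in eight variables. Square-root cancellation on the minor arcs would therefore give an error as large as the main term. We first prove such cancellation in mean square. A large value of the exponential sum comes from a good approximation in $K$, which determines a vector in $k^2$, and only about a divisor function's worth of denominators belong to each vector. This exchange of moduli and short vectors is the device of Daniel \cite{Da} for binary forms and of Blomer \cite{Bl} for incomplete norm forms; here it takes the shape of Lemma \ref{glue}. The mean square bound allows us to replace the minor arc integral by an average over fractions with denominators of our choice, as in Jutila's circle method \cite{Ju}. Following Munshi \cite{Mu} we choose denominators that factor, and the smaller factor yields a little more than square-root cancellation. The complete exponential sums count roots of a cubic polynomial, as in \cite{LP}, where the case $K = \Q(\zeta_8)$, $L = K \times K$ is treated by the delta method of \cite{LRV} and Rankin--Selberg theory. We need neither of these tools.

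Only the lower bound in Theorem \ref{thm1} is new. Because of the sieve, the method does not give an asymptotic formula for $\mathcal{N}(\pi, T)$.\\

\textbf{Notation:} Let $n = [k : \Q]$, let $\oo$ and $\A$ be the integers and adeles of $k$, and let $\psi$ be the standard character of $\A/k$. The absolute values $|\cdot|_v$ are normalized to satisfy the product formula and are extended to $\bar{k}_v$. For finite $v$ let $p_v$ be the size of the residue field. The absolute norm is denoted by $\Nm$. For a $k$-vector space $E$ we use the usual notation $E_v$, $E_\infty$, $E_{\A}$, fix a norm $\|\cdot\|$ on $E_\infty$, and give $E_{\A}/E$ volume $1$.

We fix a monic separable $f \in \oo[t]$ of degree $d \in \{2, 3, 4\}$ and write
$$K = k[t]/(f) = K_1 \times \ldots \times K_r, \qquad d_i = [K_i : k], \qquad \Tr = \Tr_{K/k},$$
where the $K_i$ are fields. Let $\theta$ be the class of $t$. We fix quadratic field extensions $L_i/K_i$, put $L = \prod_i L_i$, and write $N\xi = \xi\bar{\xi}$ for the norm from $L$ to $K$. We also fix $b \in \OO_K \cap K^{\times}$ and a sufficiently divisible $D_0 \in \mathbb{N}$. In particular, $D_0$ is divisible by $b$ and by the discriminants of $f$ and of the $L_i$. A place is \emph{good} if it is finite and does not divide $D_0$.

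Throughout, $B$ is a large parameter and $X = B^n$. Implied constants may depend on the fixed data, on weight functions and on $\varepsilon$, but not on $v$. The notation $A_1 \preccurlyeq A_2$ means $A_1 \ll_\varepsilon D^{O(1)} B^{\varepsilon} A_2$ for all $\varepsilon > 0$, where $D$ is the modulus introduced in Section \ref{sec3}.

\section{Heights}

Let $\omega$ be the idele with $\omega_v = B^2$ for $v \mid \infty$ and $\omega_v = 1$ otherwise, so that $|\omega| = X^2$. For $\alpha \in K_{\A}$ define
$$H_v(\alpha) = \prod_{\sigma} \max(1, |\omega_v \sigma(\alpha_v)|_v), \qquad H(\alpha) = \prod_v H_v(\alpha),$$
where $\sigma$ runs over the $d$ homomorphisms $K \to \bar{k}_v$ over $k$. We factor $H = H_1 \cdots H_r$, where $H_i$ collects the $\sigma$ that factor through $K_i$. The triangle inequality and the product formula give
\begin{equation}\label{sep}
H_i(\alpha) H_i(\alpha - \gamma) \gg H_i(\gamma) \geq X^{2d_i} \qquad (\gamma \in K, \ \gamma_i \neq 0).
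\end{equation}

Let
$$U = \{\alpha \in K : \Tr \alpha = \Tr \theta\alpha = 0\}.$$
By Euler's formula, $U$ has the basis $\theta^j/f'(\theta)$, $0 \leq j \leq d-3$. For finite $v$ we give $U_v^0 := U_v \cap \OO_{K, v}$ and $\OO_{L, v}$ volume $1$.

If $d = 4$, we put for $\lambda = (\lambda_1, \lambda_2)$
$$\iota(\lambda) = \frac{\lambda_2 - \theta\lambda_1}{f'(\theta)} \in U, \qquad F(\lambda) = N_{K/k}(\lambda_2 - \theta\lambda_1),$$
$$\|\lambda\|_v = \max(|\lambda_1|_v, |\lambda_2|_v), \qquad \mu_v(\lambda) = \min_\sigma |\lambda_2 - \sigma(\theta)\lambda_1|_v.$$
Since $f$ is separable,
\begin{equation}\label{three}
\text{the three largest of the numbers } |\lambda_2 - \sigma(\theta)\lambda_1|_v \text{ are } \asymp \|\lambda\|_v,
\end{equation}
with equality at good places. Let $H_v^+$ and $H_v^-$ be the largest and smallest of the four factors of $H_v$, and let $H^{\pm} = \prod_v H_v^{\pm}$. Then $H \asymp (H^+)^3 H^-$ on $U_{\A}$.

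\begin{lemma}\label{volume}
{\rm (a)} Let $d = 4$, $s > 1$ and $\sigma \neq \tau$. Uniformly in $\gamma \in K_v$ we have
$$\int_{U_v + \gamma} \max(1, |\omega_v \sigma(\alpha)|_v)^{-s} \max(1, |\omega_v \tau(\alpha)|_v)^{-s} \, {\rm d}\alpha \ll_s |\omega_v|_v^{-2}.$$

{\rm (b)} Let $d = 4$, $s > 2$, $s' \geq 0$ and $s + s' > 3$. Then $\int_{U_{\A}} (H^+)^{-s} (H^-)^{-s'} \ll_{s, s'} X^{-4}$.

{\rm (c)} For each $d$ we have $\int_{U_{\A}} H^{-4/5} \ll X^{4 - 2d}$, and $\int_{U_v \setminus U_v^0} H_v^{-1} \ll p_v^{-2}$ for good $v$.
\end{lemma}

\textbf{Proof.} For $d = 4$ we claim that
\begin{equation}\label{box}
\vol\{\alpha \in U_v + \gamma : |\sigma(\alpha)|_v \leq A, \ |\tau(\alpha)|_v \leq A'\} \ll AA'.
\end{equation}
Indeed, if $\iota(\lambda)$ and $\iota(\lambda')$ are differences of elements of this set, then $|\det(\lambda, \lambda')|_v \ll AA'$. Choose a pair with maximal determinant. By Cramer's rule all other differences are linear combinations of these two with coefficients of absolute value at most $1$, and \eqref{box} follows.

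Part (a) follows from \eqref{box} by dyadic decomposition. In the same way, the local factor in (b) is $O(|\omega_v|_v^{-2})$ at each place that is not good. At a good place $H_v^{\pm}$ are powers of $p_v$, and $H_v^+ = 1$ precisely on $U_v^0$. The complement of $U_v^0$ therefore contributes
\begin{equation}\label{localsum}
\ll \sum_{j \geq 1} \sum_{0 \leq i \leq j} p_v^{j(1-s) + i(1-s')} \ll p_v^{1-s} + p_v^{2-s-s'}.
\end{equation}
This is summable over $v$, which proves (b). For $d = 4$, part (c) is (b) with $(s, s') = (12/5, 4/5)$ together with \eqref{localsum} for $(s, s') = (3, 1)$. For $d = 3$ it follows from $H_v(a/f'(\theta)) \asymp \max(1, |\omega_v a|_v)^3$, with equality at good places. For $d = 2$ we have $U = 0$. \hfill $\square$\\

The next lemma will be used to count approximations. We sum first over the vectors on a given line, which costs only a divisor function.

\begin{lemma}\label{glue}
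Let $d = 4$, $s > 2$ and $s' > 1$. For every idele $\omega'$ we have
$$\sum_{\substack{\lambda \in k^2 \\ F(\lambda) \neq 0}} \prod_v \max(1, \|\omega'_v\lambda\|_v)^{-s} \max(1, \mu_v(\omega'_v\lambda))^{-s'} \ll_{s, s'} |\omega'|^{-s}.$$
\end{lemma}

\textbf{Proof.} Fix $t \in \PP^1(k)$ with $F(t) \neq 0$ and consider the vectors $\lambda$ that represent $t$. The ratios $\kappa_v = \|\lambda\|_v/\mu_v(\lambda)$ depend only on $t$. They are $\gg 1$, and at good places they are non-negative powers of $p_v$. By \eqref{three} and the product formula for $F(\lambda)$ we have $\prod_v \kappa_v \asymp \mathcal{H}(t)^4$. Put $z_v = \|\omega_v'\lambda\|_v$. Since $\prod_v z_v = |\omega'|\mathcal{H}(t)$, the summand equals
$$(|\omega'|\mathcal{H}(t))^{-s} \prod_v \max(1, z_v^{-1})^{-s} \max(1, z_v/\kappa_v)^{-s'}.$$
Prescribe $z_v \in p_v^{\mathbb{Z}}$ at all finite places, and a dyadic interval for $z_v$ at all infinite places. This leaves $O(1)$ vectors $\lambda$, because the ratio of two of them is a unit with bounded conjugates. Writing $p_v = 2$ for $v \mid \infty$, we see that the sum over $\lambda$ of the last product is
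$$\ll \prod_v \sum_{j \in \mathbb{Z}} \max(1, p_v^{-j})^{-s} \max(1, p_v^j/\kappa_v)^{-s'}.$$
The inner sum is $1 + O(p_v^{-s} + p_v^{-s'})$ if $\kappa_v = 1$, and it is always $O(\log(2 + \kappa_v))$. Hence the product is $O(\mathcal{H}(t)^{\varepsilon})$. Finally $\sum_t \mathcal{H}(t)^{-s+\varepsilon}$ converges for $\varepsilon < s - 2$. \hfill $\square$

\section{Theta series}\label{sec3}

Let $V$ be the affine cone defined by
\begin{equation}\label{torsor}
b N\xi = x - \theta y.
\end{equation}
Since $\xi$ determines $x$ and $y$, we regard $V(k)$ as a subset of $L$. Fix a real function $w \in C_c^\infty(L_\infty)$. Let $D \in \mathbb{N}$, and let $\phi$ be a function on the finite adeles of $L$ that takes values in $[0, 1]$, is supported on $\widehat{\OO}_L$ and is invariant under $D\widehat{\OO}_L$. Put $\Phi(\xi) = w(\xi_\infty/B)\phi(\xi_{\rm fin})$, and for $\alpha \in K_{\A}$ let
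$$\Theta(\alpha) = \sum_{\xi \in L} \Phi(\xi) \psi(\Tr(\alpha b N\xi)), \qquad G(\alpha) = \int_{L_{\A}} \Phi(\xi) \psi(\Tr(\alpha b N\xi)) \, {\rm d}\xi.$$

\begin{theorem}\label{thm3}
Uniformly in $\phi$ and $D$ we have
$$\sum_{\xi \in V(k)} \Phi(\xi) = \int_{U_{\A}} G(\alpha) \, {\rm d}\alpha + O\bigl(D^{O(1)} X^4 B^{-1/40}\bigr).$$
\end{theorem}

The proof is completed in Section \ref{sec6}. Let $C_0$ be a large constant. We call $\gamma \in K$ an \emph{approximant} of $\alpha \in K_{\A}$ if $H_i(\alpha - \gamma) \leq C_0 X^{d_i}$ for all $i$.

\begin{lemma}\label{weyl}
Let $\alpha \in K_{\A}$.

{\rm (a)} There exists an approximant of $\alpha$, and every approximant $\gamma$ satisfies
$$\Theta(\alpha) \ll D^{O(1)} X^{2d} H(\alpha - \gamma)^{-1}.$$

{\rm (b)} We have $G(\alpha) \ll D^{O(1)} X^{2d} H(\alpha)^{-1}$.

{\rm (c)} If $H(\alpha), D \leq B^{1/4}$, then $\Theta(\alpha) = G(\alpha) + O(1)$.
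\end{lemma}

\textbf{Proof.} (a) The functions $\Theta$ and $H_i$ are invariant under $\widehat{\OO}_K$, and $\Theta$ is invariant under $K$. By strong approximation we may assume $\alpha \in K_\infty$. In $|\Theta(\alpha)|^2$ we write the two variables as $\xi + h$ and $\xi$, apply Poisson summation in $\xi$, and rename $b\bar{h}$ as $h$. For any fixed $A$ this gives
$$|\Theta(\alpha)|^2 \ll X^{2d} \sum_{\substack{h \in \OO_L \\ \|h\| \ll B}} \ \sum_{h' \in (DD_0)^{-1}\OO_L} (1 + B\|\alpha h - h'\|)^{-A}.$$
We multiply $h$ and $h'$ by $DD_0$ and express them in a $K$-basis of $L$ whose $\OO_K$-span contains $\OO_L$. Each of the two coordinates gives the same sum, so that
$$\Theta(\alpha) \ll D^{O(1)} X^d \prod_{i=1}^r \sum_{u \in \Lambda_i} (1 + \|u\|)^{-10n},$$
where
$$\Lambda_i = \{(c/B, \, B(\alpha_i c - c')) : c, c' \in \OO_{K_i}\} \subseteq K_{i, \infty}^2.$$
This lattice has covolume $\asymp 1$ and rank $2e$, where $e = nd_i$. As it is an $\OO_{K_i}$-module, its successive minima satisfy $\ell_1 \asymp \ell_e$ and $\ell_{e+1} \asymp \ell_{2e}$. Minkowski's second theorem gives $\ell_1 \ll 1 \ll \ell_{e+1}$. A ball of radius $R \geq 1$ therefore contains $O(R^{2e}\ell_1^{-e})$ lattice points, and the sum over $\Lambda_i$ is $O(\ell_1^{-e})$.

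Let $(c, c')$ correspond to a shortest vector. Then $c \neq 0$ since $B$ is large, and we put $\gamma_i = c'/c$. The finite places contribute at most $|\Nm c|$ to $H_i(\alpha - \gamma)$, so
$$H_i(\alpha - \gamma) \leq \prod_{\sigma : K_i \to \mathbb{C}} \max\bigl(|\sigma(c)|, B^2|\sigma(\alpha_i c - c')|\bigr) \ll \ell_1^e X^{d_i}.$$
Thus $\gamma = (\gamma_i)$ is an approximant and satisfies the stated bound. Let $\gamma'$ be another approximant. For each $i$, either $\gamma_i' = \gamma_i$, or $H_i(\alpha - \gamma) \asymp H_i(\alpha - \gamma') \asymp X^{d_i}$ by \eqref{sep}. Hence the bound holds for $\gamma'$ too.

(b) The same differencing gives
$$|G(\alpha)|^2 \ll X^{2d} \int (1 + B\|\alpha_\infty h_\infty\|)^{-A} \, {\rm d}h,$$
where $h \in L_{\A}$ is subject to $\|h_\infty\| \ll B$ and $h_{\rm fin}, \, DD_0\alpha_{\rm fin}h_{\rm fin} \in \widehat{\OO}_L$. Evaluating place by place, we find that the integral is $\ll D^{O(1)} X^{2d} H(\alpha)^{-2}$.

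(c) We apply Poisson summation to $\Theta(\alpha)$. The zero frequency is $G(\alpha)$. Let $m \leq H(\alpha)$ be the norm of the denominator of $\alpha_{\rm fin}$. The finite part of the summand is periodic modulo $mD$, so the other frequencies have size $\gg (mD)^{-1} \geq B^{-1/2}$. The $j$-th derivatives of the archimedean part are $\ll_j (H(\alpha)/B)^j \leq B^{-3j/4}$. Repeated integration by parts completes the proof. \hfill $\square$

\section{Major arcs}

By Lemmas \ref{weyl}(b) and \ref{volume}(c), the integral in Theorem \ref{thm3} converges absolutely and is $O(D^{O(1)}X^4)$. The sum is $O(X^{2d})$. We may therefore assume from now on that
$$D \leq B^{1/1000}.$$
Since $U$ is the annihilator of $k + k\theta$, orthogonality gives
$$\sum_{\xi \in V(k)} \Phi(\xi) = \int_{U_{\A}/U} \Theta(\alpha) \, {\rm d}\alpha.$$
Let $\mathfrak{M} \subseteq U_{\A}/U$ be the set of points that have an approximant in $U$, and let $\mathfrak{m}$ be its complement. Every point of $\mathfrak{M}$ has a representative with approximant $0$. By \eqref{sep}, the set $\{\alpha \in U_{\A} : H(\alpha) \leq B^{1/4}\}$ maps injectively to $\mathfrak{M}$. On this set we use Lemma \ref{weyl}(c), and outside it Lemma \ref{weyl}(a) and (b). With Lemma \ref{volume}(c) we obtain
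\begin{equation}\label{major}
\int_{\mathfrak{M}} \Theta - \int_{U_{\A}} G \ll 1 + D^{O(1)} X^{2d} \int_{\substack{\alpha \in U_{\A} \\ H(\alpha) > B^{1/4}}} \frac{{\rm d}\alpha}{H(\alpha)} \ll D^{O(1)} X^4 B^{-1/20}.
\end{equation}

If $d = 2$, then $\mathfrak{m}$ is empty. The same is true for $d = 3$. Indeed, the argument of Lemma \ref{weyl}(a), with $k$ in place of $K_i$, shows that for $a \in \A$ there is $a_0 \in k$ with $\prod_v \max(1, |\omega_v(a - a_0)|_v) \ll X$. If $C_0$ is large enough, then $a_0/f'(\theta)$ is an approximant of $a/f'(\theta)$. This proves Theorem \ref{thm3} for $d \leq 3$. In the next two sections we assume $d = 4$.

\section{Minor arcs I}

In this section we establish square-root cancellation on average.

\begin{lemma}\label{meansquare}
We have $\int_{\mathfrak{m}} |\Theta|^2 \preccurlyeq X^8$.
\end{lemma}

\textbf{Proof.} The map $\gamma \mapsto \lambda = (\Tr \gamma, \Tr \theta\gamma)$ identifies $K/U$ with $k^2$. Every $\alpha \in \mathfrak{m}$ has an approximant $\gamma$ with $\lambda \neq 0$, and $H(\alpha - \gamma) \ll X^4$.

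We first treat the points with an approximant such that $F(\lambda) \neq 0$. By Lemma \ref{weyl}(a) and unfolding, they contribute
\begin{equation}\label{unfold}
\ll D^{O(1)} X^{16 + 8\varepsilon} \sum_{\substack{\gamma \in K/U \\ F(\lambda) \neq 0}} \prod_v J_v(\lambda), \qquad J_v(\lambda) = \int_{U_v + \gamma} H_v(\alpha)^{-2-2\varepsilon} \, {\rm d}\alpha.
\end{equation}
Given $\alpha \in U_v + \gamma$, order the homomorphisms so that $|\sigma_1(\alpha)|_v \geq \ldots \geq |\sigma_4(\alpha)|_v$. We have $\lambda = (\Tr \alpha, \Tr \theta\alpha)$ and hence
$$\lambda_2 - \sigma_1(\theta)\lambda_1 = \sum_{j=2}^4 (\sigma_j(\theta) - \sigma_1(\theta))\sigma_j(\alpha).$$
It follows that $|\sigma_1(\alpha)|_v \gg \|\lambda\|_v$ and $|\sigma_2(\alpha)|_v \gg \mu_v(\lambda)$. We integrate the remaining two factors of $H_v$ by Lemma \ref{volume}(a), getting
$$J_v(\lambda) \ll |\omega_v|_v^{-2} \max(1, \|\omega_v\lambda\|_v)^{-2-2\varepsilon} \max(1, \mu_v(\omega_v\lambda))^{-2}.$$
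Before multiplying over $v$ we must control the implied constants at the good places. If $\|\lambda\|_v \leq 1$, then $U_v + \gamma$ meets $\OO_{K, v}$, because the trace form on $\OO_{K, v} = \oo_v[\theta]$ is unimodular. In this case $J_v(\lambda) = J_v(0) = 1 + O(p_v^{-2})$ by Lemma \ref{volume}(c). If $\|\lambda\|_v > 1$, then the implied constant is at most $p_v^{\varepsilon} \leq \|\lambda\|_v^{\varepsilon}$, except at $O_\varepsilon(1)$ places. Thus
$$\prod_v J_v(\lambda) \ll X^{-4} \prod_v \max(1, \|\omega_v\lambda\|_v)^{-2-\varepsilon} \max(1, \mu_v(\omega_v\lambda))^{-2}.$$
By Lemma \ref{glue} the sum over $\lambda$ is $O(X^{-8})$, so \eqref{unfold} is $\preccurlyeq X^8$.

Now suppose that $\lambda \neq 0$ and $F(\lambda) = 0$. Then $\lambda_1 \neq 0$, and for some $i$ we have $K_i = k$ and $\lambda_2 = \theta_i\lambda_1$. After translating $\alpha$ and $\gamma$ by an element of $U$, we may assume that $\gamma_i = \lambda_1$ and $\gamma_j = 0$ for $j \neq i$. By \eqref{sep} and the inequality $H_i \leq H^+$ we have
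$$H(\alpha - \gamma) = \frac{H(\alpha) H_i(\alpha - \gamma)}{H_i(\alpha)} \gg \frac{X^2 H(\alpha)}{H_i(\alpha)^2} \gg X^2 H^+(\alpha) H^-(\alpha).$$
In particular $H^+(\alpha) \ll X^2$. By Lemmas \ref{weyl}(a) and \ref{volume}(b) these points contribute
$$\ll D^{O(1)} X^{12 + 2\varepsilon} \int_{U_{\A}} (H^+)^{-2-\varepsilon} (H^-)^{-2} \ll D^{O(1)} X^{8 + 2\varepsilon},$$
as required. \hfill $\square$

\section{Minor arcs II}\label{sec6}

Lemma \ref{meansquare} gives $\int_{\mathfrak{m}} \Theta \preccurlyeq X^4$, and we need to save a small power. Put
$$P_1 = X^{9/54}, \qquad P_2 = X^{64/54}, \qquad Q = P_1P_2 = X^{73/54}.$$
For $j = 1, 2$ consider the principal prime ideals of $\oo$ of norm in $[P_j, 2P_j]$ that split completely in every $L_i$. For each of them choose one generator all of whose conjugates are $\asymp P_j^{1/n}$, and let $\mathcal{P}_j$ be the set of these generators. By Chebotarev's theorem, $|\mathcal{P}_j| \gg P_j/\log B$. These primes are too large to divide $DD_0$. We write $\E_q$ for the average over $q = \varpi_1\varpi_2$ with $\varpi_j \in \mathcal{P}_j$.

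For each $q$ we define a probability density $g_q$ on $U_{\A}$ as a product of local densities.
\begin{itemize}
\item On $U_\infty$ we take $X^4 g_0(B^2\alpha)$, where $g_0$ is a fixed smooth, compactly supported probability density.
\item At a finite place $v \nmid q$ we take the characteristic function of $U_v^0$.
\item At the place $v$ of $\varpi \in \{\varpi_1, \varpi_2\}$ we take the uniform density $g_\varpi$ on
$$\{\iota(a/\varpi) : a \in \oo_v^2, \ F(a) \in \oo_v^{\times}\}.$$
This set has volume $(p_v - 1)(p_v - 3)$, and on it $|\sigma(\alpha)|_v = p_v$ for all $\sigma$.
\end{itemize}
Let $I(\alpha) = \E_q \sum_{\gamma \in U} g_q(\alpha + \gamma)$. We estimate in turn the three terms in
\begin{equation}\label{decomp}
\int_{\mathfrak{m}} \Theta = \int_{\mathfrak{m}} \Theta \cdot (1 - I) - \int_{\mathfrak{M}} \Theta I + \int_{U_{\A}/U} \Theta I.
\end{equation}

\begin{lemma}\label{jutila}
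We have $\int_{U_{\A}/U} |1 - I|^2 \preccurlyeq X^4 Q^{-3}$.
\end{lemma}

\textbf{Proof.} The characters of $U_{\A}/U$ are $\iota(a) \mapsto \psi(a_2m_1 - a_1m_2)$ with $m \in k^2$. We have $\widehat{I}(0) = 1$, and $\widehat{I}(m) = 0$ unless $m \in D_0^{-1}\oo^2$. By the decay of $\widehat{g}_0$, the terms with $\|m\| > B^{2+\varepsilon}$ contribute negligibly to Parseval's identity. For the others we use
$$|\widehat{I}(m)| \leq \prod_{j=1}^2 \E_{\varpi \in \mathcal{P}_j} |\widehat{g}_\varpi(m)|.$$
Here $\widehat{g}_\varpi(m)$ is the average of an additive character over the complement of the four lines $F(a) = 0$ in $(\oo/\varpi)^2$. It is $O(P_j^{-2})$ if $\varpi \nmid F(m)$, it is $O(P_j^{-1})$ if $\varpi \nmid m$, and it is always bounded by $1$.

If $F(m) \neq 0$, then only $O(1)$ of our primes divide $F(m)$. Hence
$$|\widehat{I}(m)|^2 \preccurlyeq Q^{-4} \sum_{e \mid m} (\Nm e)^2,$$
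where $e$ runs over the $O(Q)$ elements of $\{1\} \cup \mathcal{P}_1 \cup \mathcal{P}_2 \cup \mathcal{P}_1\mathcal{P}_2$. Each $e$ divides $\preccurlyeq X^4(\Nm e)^{-2}$ of the vectors $m \neq 0$, so these terms contribute $\preccurlyeq X^4Q^{-3}$. There are $\preccurlyeq X^2$ vectors $m \neq 0$ with $F(m) = 0$. Each is divisible by $O(1)$ of our primes, so $\widehat{I}(m) \preccurlyeq Q^{-1}$. They contribute $\preccurlyeq X^2Q^{-2} \leq X^4Q^{-3}$. \hfill $\square$

\begin{lemma}\label{overlap}
We have $\int_{\mathfrak{M}} |\Theta| I \preccurlyeq X^2Q$.
\end{lemma}

\textbf{Proof.} Let $\alpha$ lie in the support of $g_q$ and have an approximant $\gamma = \iota(\lambda) \in U$. Then $F(\lambda) \neq 0$. For otherwise some $\gamma_i$ would vanish, and then $H_i(\alpha - \gamma) \geq Q^{d_i} > C_0X^{d_i}$. Lemma \ref{weyl}(a) now gives
$$\int_{\mathfrak{M}} |\Theta| I \ll D^{O(1)} X^{8 + 4\varepsilon} \, \E_q \sum_{F(\lambda) \neq 0} \int_{U_{\A}} g_q(\alpha) H(\alpha - \iota(\lambda))^{-1-\varepsilon} \, {\rm d}\alpha.$$
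On the support of $g_q$ we have $H_v(\alpha - \gamma) \asymp H_v(\gamma)$ for $v \nmid q$, with equality at finite places. For $v \mid q$ we claim that the local integral is $\ll p_v^{-2} H_v(q\gamma)^{-1-\varepsilon}$. If $\|\lambda\|_v \leq p_v$, then $H_v(q\gamma) = 1$, and the claim follows from $g_\varpi \ll p_v^{-2}$ and Lemma \ref{volume}(c). If $\|\lambda\|_v > p_v$, then $H_v(\alpha - \gamma) \geq p_v^3 H_v(q\gamma)$ by \eqref{three}, which is more than enough.

Let $\omega'$ be obtained from $\omega$ by changing the components at $v \mid q$ to $q$, so that $|\omega'| \asymp X^2/Q$. By \eqref{three} and Lemma \ref{glue} with $s = 3$, $s' = 1 + \varepsilon$, the sum over $\lambda$ is $\ll Q^{-2}(X^2/Q)^{-3} = QX^{-6}$. \hfill $\square$

\begin{lemma}\label{dual}
We have $\int_{U_{\A}/U} \Theta I \preccurlyeq X^8Q^{-4} + Q^3P_1^{-1/2}$.
\end{lemma}

\textbf{Proof.} We unfold, fix $\alpha_\infty \ll B^{-2}$ and absorb its phase into $w$. The resulting weight $\tilde{w}$ lies in a bounded subset of $C_c^\infty(L_\infty)$. Integrating over the finite places leaves us with
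$$\Sigma = \E_q \sum_{\xi \in \OO_L} \tilde{w}(\xi/B) \phi(\xi) u_{\varpi_1}(\xi) u_{\varpi_2}(\xi), \qquad u_\varpi(\xi) = \int_{U_v} g_\varpi(\alpha) \psi_v(\Tr(\alpha b N\xi)) \, {\rm d}\alpha.$$

The function $u_\varpi$ is periodic modulo $\varpi$, and we compute its Fourier coefficients. Let $\mathbb{F} = \oo/\varpi$, $p = |\mathbb{F}|$ and $\chi = \psi_v(\cdot/\varpi)$. Since $\varpi$ splits completely, $\OO_L/\varpi$ has coordinates $(\xi_j, \xi_j')_{1 \leq j \leq 4} \in \mathbb{F}^8$ in which
$$u_\varpi(\xi) = \frac{1}{(p-1)(p-3)} \sum_{\substack{a \in \mathbb{F}^2 \\ F(a) \neq 0}} \chi\Bigl(\sum_{j=1}^4 l_j(a) \xi_j\xi_j'\Bigr).$$
Here $l_1, \ldots, l_4$ are the linear factors of $F$, suitably scaled. The Fourier coefficient at $c = (c_j, c_j')$ is
$$\frac{p^{-4}}{(p-1)(p-3)} \sum_{\substack{a \in \mathbb{F}^2 \\ F(a) \neq 0}} \chi\Bigl(-\sum_{j=1}^4 \frac{c_jc_j'}{l_j(a)}\Bigr) = \frac{R_\varpi(c)}{p^3(p-1)(p-3)},$$
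where, after summing over the scalar multiples of $a$,
$$R_\varpi(c) = \Bigl|\Bigl\{a \in \PP^1(\mathbb{F}) : F(a) \neq 0, \ \sum_{j=1}^4 \frac{c_jc_j'}{l_j(a)} = 0\Bigr\}\Bigr| - \frac{p-3}{p}.$$
This is unchanged when $c$ is multiplied by an element of $\mathbb{F}^{\times}$. If $\varpi \nmid Nc$, then some $c_jc_j'$ is non-zero, and clearing denominators gives a non-zero binary cubic form. In this case $|R_\varpi(c)| \leq 3$. The remaining $c$ form a proportion $O(p^{-4})$ and satisfy $|R_\varpi(c)| \leq p$. Moreover, the Fourier coefficients sum to $u_\varpi(0) = 1$. We conclude that
\begin{equation}\label{moments}
\frac{1}{p^8} \sum_{c \bmod \varpi} R_\varpi(c) \ll p^{-3}, \qquad \frac{1}{p^8} \sum_{c \bmod \varpi} R_\varpi(c)^2 \ll 1.
\end{equation}

We apply Poisson summation to $\Sigma$ and write the frequencies as $c/(DD_0q)$ with $c \in \OO_L$. With
$$Z = DD_0Q^{1/n}B^{-1} = DD_0B^{19/54}$$
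this gives
$$\Sigma = \frac{X^8}{Q^5} \, \E_q \sum_{c \in \OO_L} w_q(c/Z) \phi_q(c) R_{\varpi_1}(c) R_{\varpi_2}(c).$$
Here $w_q$ lies in a bounded set of Schwartz functions, and $\phi_q$ is bounded by $1$ and periodic modulo $DD_0$. The term $c = 0$ is $O(X^8Q^{-4})$, and the terms with $\|c\| > ZB^{\varepsilon}$ are negligible. For the other terms $Nc \neq 0$, since the $L_i$ are fields, and $\|Nc\| \ll Z^2B^{2\varepsilon} = o(P_2^{1/n})$. Hence $\varpi_2 \nmid Nc$ and $|R_{\varpi_2}(c)| \leq 3$. By the Cauchy--Schwarz inequality,
$$\Sigma \preccurlyeq \frac{X^8}{Q^4} + \frac{X^8Z^{4n}}{Q^5} \max_{\varpi_2} \Bigl(\sum_{c \in \OO_L} \bigl|\E_{\varpi_1} w_q(c/Z) \phi_q(c) R_{\varpi_1}(c)\bigr|^2\Bigr)^{1/2}.$$

We open the square. For given $\varpi_1, \varpi_1'$, the arithmetic part of the summand is periodic modulo $DD_0\varpi_1\varpi_1'$, and all conjugates of this modulus are $\asymp ZB^{-1/54}$. In a second application of Poisson summation, all non-zero frequencies are therefore negligible. By the Chinese remainder theorem and \eqref{moments}, the zero frequency is $O(Z^{8n}P_1^{-6})$ if $\varpi_1 \neq \varpi_1'$, and $O(Z^{8n})$ if $\varpi_1 = \varpi_1'$. Thus the sum over $c$ is $\preccurlyeq Z^{8n}/P_1$. Since $Z^n \preccurlyeq Q/X$, the lemma follows. \hfill $\square$\\

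We insert Lemmas \ref{meansquare}--\ref{dual} into \eqref{decomp}, using the Cauchy--Schwarz inequality for the first term. This gives
$$\int_{\mathfrak{m}} \Theta \preccurlyeq \frac{X^6}{Q^{3/2}} + X^2Q + \frac{X^8}{Q^4} + \frac{Q^3}{P_1^{1/2}} \ll X^{4 - 1/36}.$$
Together with \eqref{major}, this proves Theorem \ref{thm3}.

\section{Sieving}

Let $M$ be a multiple of $D_0$ that is divisible by all primes up to a sufficiently large constant. Let $S$ consist of the infinite places and the places dividing $M$. For each $v \in S$ fix a point $\xi_v \in V(k_v) \cap L_v^{\times}$, integral if $v$ is finite, and a neighbourhood $\mathcal{B}_v \subseteq L_v$ of $\xi_v$.

\begin{lemma}\label{sieve}
There are $\gg X^4(\log B)^{-r/2}$ points $(x : y) \in \PP^1(k)$ of height $O(X^2)$ that come from a solution $\xi \in \OO_L$ of \eqref{torsor} with the following properties:
\begin{itemize}
\item[(i)] $\xi \in \mathcal{B}_v$ for finite $v \in S$, and $\xi/B \in \mathcal{B}_v$ for $v \mid \infty$;
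\item[(ii)] $\max(|x|_v, |y|_v) = 1$ for $v \notin S$;
\item[(iii)] $\xi$ is not divisible by any prime ideal $\mathfrak{p} \nmid M$ of $\OO_K$.
\end{itemize}
\end{lemma}

\textbf{Proof.} We may assume that each $\mathcal{B}_v$ is a compact subset of $L_v^{\times}$, and a residue class in $\OO_{L, v}$ if $v$ is finite. Choose $w \geq 0$ supported in $\prod_{v \mid \infty} \mathcal{B}_v$ and positive at $(\xi_v)_{v \mid \infty}$.

We begin with the local densities. If $\phi = \prod_p \phi_p$ factors over the rational primes, then the main term in Theorem \ref{thm3} is $X^4 \mathfrak{S}_\infty(w) \prod_p \mathfrak{S}_p(\phi_p)$, where
$$\mathfrak{S}_p(\phi_p) = \int_{U \otimes \Q_p} \int_{L \otimes \Q_p} \phi_p(\xi) \psi_p(\Tr(\alpha b N\xi)) \, {\rm d}\xi \, {\rm d}\alpha,$$
and similarly at $\infty$. Consider the image of the measure $\phi_p \, {\rm d}\xi$ under the map $\xi \mapsto bN\xi$ to $(K/(k + k\theta)) \otimes \Q_p$. Its Fourier transform is the inner integral, which is integrable by the proof of Lemma \ref{weyl}(b) and by Lemma \ref{volume}(c). The image measure thus has a continuous density, whose value at $0$ is $\mathfrak{S}_p(\phi_p)$. In particular $\mathfrak{S}_p$ is monotone in $\phi_p$. The map is a submersion at invertible $\xi$, so $\mathfrak{S}_p(\phi_p) > 0$ if $\phi_p$ is positive at an invertible point of $V$. In the same way $\mathfrak{S}_\infty(w) > 0$.

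Let $v$ be good and let $\mathfrak{A}$ be an ideal of finite index in $\OO_{L, v}$. The integral of $\psi_v(\Tr(\alpha bN\xi))$ over $\xi \in \mathfrak{A}$ equals $\vol(\mathfrak{A})$ for $\alpha \in U_v^0$. For any $\alpha$, differencing bounds the square of its modulus by
$$\vol(\mathfrak{A}) \vol\{h \in \OO_{L, v} : \alpha h \in \mathfrak{A}^{-1}\} \leq \vol\{h \in \OO_{L, v} : \alpha h \in \OO_{L, v}\} = H_v(\alpha)^{-2}.$$
From Lemma \ref{volume}(c) we infer that
\begin{equation}\label{density}
\mathfrak{S}_p(\mathbf{1}_{\mathfrak{A}}) = (\Nm \mathfrak{A})^{-1} + O(p^{-2})
\end{equation}
for $p \nmid D_0$ and every ideal $\mathfrak{A} \mid p$ of $\OO_L$.

For $p \nmid D_0$ the prime ideals of $\OO_L$ of norm $p$ come in conjugate pairs. Let $\nu(p)$ be the number of pairs, and mark one ideal in each pair. Let $\Omega_p$ be the set of $\xi$ for which the ideal $(\xi, p)$ is neither $\OO_L$ nor a marked prime. By \eqref{density} and inclusion-exclusion,
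$$\rho(p) := \frac{\mathfrak{S}_p(\mathbf{1}_{\Omega_p})}{\mathfrak{S}_p(\mathbf{1}_{\OO_L})} = \frac{\nu(p)}{p} + O(p^{-2}).$$
By our choice of $M$, for $p \nmid M$ the denominator is positive and $0 \leq \rho(p) \leq 1/2$. The prime ideal theorem for $L_1, \ldots, L_r$ gives
$$\prod_{p < z, \, p \nmid M} (1 - \rho(p)) \asymp (\log z)^{-r/2}.$$

Now attach the weight $w(\xi/B)$ to each $\xi \in V(k) \cap \OO_L$ satisfying (i). Let $e \in \mathbb{N}$ be squarefree and coprime to $M$. By Theorem \ref{thm3}, the total weight of the $\xi$ that lie in $\Omega_p$ for all $p \mid e$ is
$$CX^4 \prod_{p \mid e} \rho(p) + O(e^{O(1)} X^4 B^{-1/40}),$$
with a constant $C > 0$. For sufficiently small fixed $\eta > 0$, the errors with $e \leq B^{\eta}$ add up to $O(X^4B^{-1/80})$. The fundamental lemma of sieve theory \cite[Chapter 6]{FI} then shows that for $z = B^{\eta'}$, with $\eta'/\eta$ sufficiently small and fixed, the $\xi$ that avoid $\Omega_p$ for all $p < z$, $p \nmid M$, have total weight at least
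$$\frac{1}{2} CX^4 \prod_{p < z, \, p \nmid M} (1 - \rho(p)) + O(X^4B^{-1/80}) \gg X^4(\log B)^{-r/2}.$$

A pair $(x, y)$ comes from only $O(1)$ of these $\xi$. Indeed, by (i) there are $O(1)$ choices for the part of the ideal $(\xi)$ above $M$. Its part above any other $p < z$ is a power of a marked prime and is therefore determined by $N\xi$. Apart from these, $N\xi$ has only $O(1/\eta')$ prime factors. So there are $O(1)$ possible ideals $(\xi)$, and each has $O(1)$ generators satisfying (i). We thus obtain $\gg X^4(\log B)^{-r/2}$ pairs $(x, y) \in D_0^{-1}\oo^2$, all of which satisfy
\begin{equation}\label{size}
\max(|x|_v, |y|_v) \asymp |\omega_v|_v \qquad (v \in S).
\end{equation}

It remains to impose (ii) and (iii). If either fails above a prime $p \nmid M$, then $(\xi, p)$ has norm at least $p^2$, so $p \geq z$. A given place $v \notin S$ divides both coordinates of $O(X^4p_v^{-2})$ pairs. Hence (ii) fails for $O(X^4/z)$ pairs, which we discard. By \eqref{size}, the remaining pairs define points of height $\asymp X^2$, and each point occurs $O(1)$ times.

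For (iii) we use a spacing argument, as in the squarefree sieve of Greaves \cite{Gr}. Suppose that $\xi$ is divisible by a prime $\mathfrak{p}$ of $K_i$ above $v \notin S$. Then $z \leq p_v \leq \Nm \mathfrak{p} \ll X^{d_i}$ and $\mathfrak{p}^2 \mid x - \theta y$. If two different points $(x : y)$, $(x' : y')$ belong to the same $\mathfrak{p}$, then $\mathfrak{p}^2 \mid xy' - x'y$, whence $|N_{k/\Q}(xy' - x'y)| \gg p_v^2$. By \eqref{size} they have distance $\gg (p_v^2/X^4)^{1/n}$ in the compact $n$-dimensional manifold $\PP^1(k_\infty)$. Each $\mathfrak{p}$ therefore excludes $O(1 + X^4p_v^{-2})$ points, and in total we lose
$$\ll \frac{X^4}{z} + \frac{X^{\max_i d_i}}{\log X}$$
points. Since $\max_i d_i = 4$ forces $r = 1$, this is $o(X^4(\log B)^{-r/2})$. \hfill $\square$

\section{Rational points}

\textbf{Proof of Theorem \ref{thm2}(a).} A change of coordinates on $\PP^1$ alters heights by a bounded factor. We may thus assume that the given fibre lies over $(1 : 0)$, and that the non-split fibres lie over the zeros of a monic separable $f \in \oo[t]$, where $t = x/y$. Let $L_i$ be a quadratic extension of $K_i = k(m_i)$ that splits the fibre over $m_i$.

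We recall the standard criterion for local solubility, see \cite{Sk}. Spread out $\pi$ over $\oo[1/M]$ with $M$ sufficiently divisible. Let $v \notin S$, and let $\bar{t}$ be the reduction of $t \in \PP^1(k)$ modulo $v$. The fibre over $\bar{t}$ is split if $\bar{t}$ is not a zero of $f$. It is also split if $\bar{t}$ is a zero of $f$ and the corresponding prime of $K$ splits in $L$. In both cases the Lang--Weil estimate and Hensel's lemma give $Y_t(k_v) \neq \emptyset$.

We apply Lemma \ref{sieve} with $b = 1$ and $\xi_v = 1$ for all $v \in S$, which corresponds to $(x, y) = (1, 0)$. Let $t = (x : y)$ be one of the resulting points. If the $\mathcal{B}_v$ are small enough, then $Y_t(k_v) \neq \emptyset$ for $v \in S$ by the implicit function theorem. Now let $v \notin S$, and suppose that $\bar{t}$ is a zero of $f$. The corresponding prime $\mathfrak{p}$ divides $x - \theta y = N\xi$. If it were inert in $L$, it would divide $\xi$, contrary to (iii). Hence it splits, and $Y_t$ is everywhere locally soluble. We conclude by choosing $B$ so that $X^2$ is a small constant multiple of $T$. \hfill $\square$\\

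\textbf{Proof of Theorem \ref{thm1}.} The upper bound is \eqref{serre}. In rank $2$, $3$ or $4$, the lower bound follows from Theorem \ref{thm2}(a) and the Hasse principle for conics. In rank at most $1$, the Brauer class of the generic fibre is unramified on an affine line and hence constant. It vanishes by our hypothesis, so $r = 0$ and every smooth fibre over $\PP^1(k)$ is soluble. \hfill $\square$\\

\textbf{Proof of Theorem \ref{thm2}(b).} Choose coordinates such that the fibre at infinity is smooth, and let $f$ and $L$ be as above. Let $W \subseteq V$ be the open subset on which $(x, y) \neq (0, 0)$ and, for each $i$, at most one of the $2d_i$ conjugates of the $L_i$-component of $\xi$ vanishes. This is the smooth irreducible variety introduced in \cite[Section 9.2.2]{HW}. Multiplying $b$ by an element of $k^{\times}$ does not change it, so our assumption $b \in \OO_K$ is harmless.

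We use the following result of Harpaz, Wei and Wittenberg \cite[Theorem 4.1 and Section 6]{HWW}: \emph{the conclusion of {\rm (b)} holds if, for every $b \in K^{\times}$ and every place $v_0$, the variety $W$ satisfies strong approximation off $v_0$.} (Strong approximation implies their Conjecture ${\rm F}_+$ for these data, and that implies the conclusion.)

Let $(\xi_v)$ be an adelic point of $W$, and take $M$ so divisible that $S$ contains $v_0$ and any prescribed finite set of places. We need a point of $W(k)$ that is close to $\xi_v$ for $v \in S \setminus \{v_0\}$ and is an integral point of $W$ outside $S$. As $W$ is smooth and irreducible, we may assume that $\xi_v \in L_v^{\times}$ for $v \in S$. Let $c$ be a power of $M$ such that $c\xi_v$ is integral for all finite $v \in S$.

Choose a real number $B_0 > 1$ and an idele $\beta$ of norm $1$ whose components away from $v_0$ are $B_0$ at the infinite places and $1$ at the finite places. The group of idele classes of norm $1$ is compact. Hence there are arbitrarily large $j$ and elements $u \in k^{\times}$ such that $\beta^j/u$ is as close to $1$ as we wish. In particular, $u$ is a unit outside $S$. Lemma \ref{sieve}, applied to the points $c\xi_v$ with $B = B_0^j$, provides a solution $\xi$, and by (i) the point $\xi/(cu)$ is close to $\xi_v$ for $v \in S \setminus \{v_0\}$.

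Finally let $v \notin S$. By (ii), at most one conjugate of $x - \theta y$ vanishes modulo $v$. By (iii), the two conjugates of $\xi$ above it do not both vanish. Thus $\xi/(cu)$ is an integral point of $W$ at $v$, and the proof is complete. \hfill $\square$

\end{document}
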